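\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,latexsym}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{df}[thm]{Definition}
\newcommand{\dist}{{\rm dist}}
\newcommand{\iv}{^{-1}}
\newcommand{\pf}{\noindent{\em Proof.} }

\begin{document}

\title{Random Graphs and Coarse Embeddings\\ of Groups into Combable Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct a finitely presented group with solvable word problem which does not
embed coarsely into any combable space of bounded geometry. In particular it does not
embed into any CAT(0) space, injective space or Helly graph of bounded geometry. This
answers Gromov's question about embeddings into non-positively curved spaces, for groups
and for targets of bounded geometry. The obstruction is a gap in the possible sizes of
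quotients of a random regular graph. We also construct an infinite finitely presented
group which has no non-trivial action on a combable graph of bounded degree.
\end{abstract}

\tableofcontents

\section{Introduction}

A sequence of maps $\sigma_t\colon Y\to Y$, $t=0,1,2,\dots$, is called a {\em $K$-combing}
of a metric space $Y$ with base point $o$ if for every $y\in Y$ we have $\sigma_0(y)=o$,
$\sigma_t(y)=y$ for all $t$ starting with some $t(y)$, and
$$\dist(\sigma_t(y),\sigma_{t+1}(y))\le K,\qquad
\dist(\sigma_t(y),\sigma_t(y'))\le K\,\dist(y,y')+K$$
for all $t,y,y'$. A space having a combing is called {\em combable}. We impose no bound
on the lengths of the combing paths and no computability condition. Combings come from
the theory of automatic groups \cite{WPG}, and combability is one of the weakest forms of
non-positive curvature.

We call a metric space {\em discrete} if all its balls are finite. For a discrete space
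with base point $o$, let $V(R,\rho)$ be the largest number of points in a ball of radius
$R$ whose center is within distance $\rho$ of $o$. A metric space has {\em bounded
geometry} if it is quasi-isometric to a discrete space in which $V(R,\rho)$ is bounded
for each fixed $R$. If we require only that $\log V(R,\rho)=o(\rho)$ for each fixed $R$,
we say that the space has {\em subexponential geometry}. Graphs of bounded degree and
proper spaces with cocompact isometry groups have bounded geometry.

A map $\phi$ from a finitely generated group to a metric space is a {\em coarse
embedding} if it is Lipschitz and $\dist(\phi(g),\phi(h))\to\infty$ as
$\dist(g,h)\to\infty$. An orbit map of a metrically proper isometric action is an
example.

Gromov \cite{G1} asked whether every metric space embeds coarsely into a space of
non-positive curvature. For CAT(0) targets Eskenazis, Mendel and Naor \cite{EMN} gave a
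negative answer, but their spaces do not have bounded geometry and so cannot be found
inside finitely generated groups. For groups, the known obstructions come from the
spectral gap. Groups containing expanders \cite{G2}, \cite{AD}, \cite{Os} do not embed
coarsely into a Hilbert space. The same method applies to CAT(0) spaces with uniformly
controlled singularities \cite{G2}, \cite{IKN}, \cite{NS}, for example to proper
cocompact geodesically complete ones \cite{To}.

These arguments need a barycenter and information about the tangent cones of the target.
Such information cannot simply be omitted: Kondo \cite{Ko} showed that expanders of
logarithmic girth do embed into a CAT(0) space. A combable space, or a Helly graph, has
no such Hilbert-like structure at all. As far as we know, it was not known whether every
finitely generated group embeds coarsely into a combable space of bounded geometry. Our
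main result shows that this is false.

\begin{thm}\label{th1}
There is a finitely presented group $H$ with solvable word problem which has no coarse
embedding into a combable space of bounded geometry. Moreover, $H$ has no coarse
embedding into a combable space of subexponential geometry.
\end{thm}

The class of combable spaces contains
\begin{itemize}
\item Cayley graphs of automatic and of semihyperbolic groups \cite{WPG}, \cite{AB},
\item geodesic hyperbolic spaces, CAT(0) spaces and Busemann spaces,
\item injective metric spaces \cite{La} and Helly graphs \cite{Helly}.
\end{itemize}
It is closed under finite products and quasi-isometries. The targets in Theorem
\ref{th1} are not assumed to be homogeneous or finite dimensional.

Some bound on the local geometry is necessary, and local finiteness is not enough.
Indeed, every finitely generated group embeds coarsely into the combinatorial horoball
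over its Cayley graph, which is a locally finite hyperbolic graph \cite{GM}.

Theorem \ref{th1} rests on the following property of random graphs. We call a map from
the vertex set of a graph to a metric space {\em $L$-Lipschitz} if the images of adjacent
vertices are at distance at most $L$.

\begin{thm}\label{th2}
For every $d\ge 3$ there is a number $b$ such that a uniformly random $d$-regular graph
$X$ with $n$ vertices has the following property with probability tending to $1$ as
$n\to\infty$. Let $Z$ be any discrete space with a $K$-combing, and let $f\colon X\to Z$
be $L$-Lipschitz. Let $\Delta\ge2$ be an integer such that every ball of radius $KL+K$ in
$Z$ has at most $\Delta$ points. Then $f$ maps at least $0.99n$ vertices into a set of at
most $\Delta^b$ points.
\end{thm}

Notice that $Z$, $K$, $L$ and $\Delta$ may depend on $X$. The idea of the proof is to
watch the number of fibers of $\sigma_tf$ which are needed to cover most of $X$. This
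number equals $1$ for $t=0$, and it grows by a factor of at most $\Delta$ when $t$ grows
by $1$. A counting argument shows that there is an interval of values, too long to jump
over, which this number never takes.

The same graphs give a fixed point theorem.

\begin{thm}\label{th3}
There is an infinite finitely presented group such that every action of this group by
automorphisms on a connected combable graph of bounded degree is trivial.
\end{thm}

Two questions are not answered here. We do not produce a finitely generated group with no
coarse embedding into an {\em arbitrary} CAT(0) space, and in view of \cite{Ko} graphs of
logarithmic girth are not suitable for that. We also do not decide whether a combable
group can contain expanders of some other kind.

\section{Preliminaries}

\subsection{Reduction to Discrete Spaces}

\begin{lm}\label{discrete}
Suppose that a finitely generated group $G$ embeds coarsely into a combable space $Y$ of
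subexponential geometry. Then there are a discrete combable space $Z$, with
$\log V(R,\rho)=o(\rho)$ for each $R$, and a Lipschitz map $G\to Z$ whose fibers have
bounded cardinality.
\end{lm}

\pf Let $p\colon Y\to Z$ be a quasi-isometry to a discrete space satisfying the condition
on $V$, and let $q$ be a quasi-inverse of $p$. Put $\sigma'_t(z)=p\sigma_tq(z)$ for
$t\le t(q(z))$, and $\sigma_t'(z)=z$ for larger $t$. The maps $\sigma'_t$ are at uniformly
bounded distance from the maps $p\sigma_tq$, so they form a combing of $Z$ with base point
$p(o)$. The composition of a coarse embedding of $G$ with $p$ is a coarse embedding. Its
fibers have bounded diameter, and therefore bounded cardinality. $\Box$

\subsection{Random Graphs and the Local Lemma}

We use the {\em pairing model} of random regular graphs. Let $dn$ be even. Attach $d$
half-edges to each of $n$ vertices, and choose a perfect matching of the $dn$ half-edges
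uniformly at random. For $2k<dn$, any $k$ given disjoint pairs belong to the matching
with probability
\begin{equation}\label{pairs}
\prod_{i=1}^k\frac1{dn-2i+1}\le (dn-2k)^{-k}.
\end{equation}

\begin{lm}\label{boll} {\rm (See \cite{B1}, \cite{B2}.)} Let $d\ge3$.
\begin{enumerate}
\item A property which holds with probability tending to $1$ in the pairing model also
holds with probability tending to $1$ for a uniformly random simple $d$-regular graph.
\item There is $h>0$ such that, with probability tending to $1$, every set $A$ of at most
$n/2$ vertices of a random $d$-regular graph is joined to its complement by at least
$h|A|$ edges.
\end{enumerate}
\end{lm}

We also need a standard form of the Lov\'asz Local Lemma.

\begin{lm}\label{lll}
Consider finitely many events, each event $B$ being determined by a set $v(B)$ of
independent random variables. Call $w(B)=2^{|v(B)|}\Pr(B)$ the {\em weight} of $B$.
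Suppose that for every variable the events involving it have total weight at most $1/2$.
Then with positive probability none of the events occurs.
\end{lm}

\pf For each variable, the product of $1-w(B')$ over the events $B'$ involving it is at
least $1/2$. Hence $\Pr(B)\le w(B)\prod(1-w(B'))$, where the product is over all $B'$
sharing a variable with $B$. This is the hypothesis of the general Local Lemma
\cite{AS}. $\Box$

\subsection{Known Facts About Graphical Presentations}

Let $\Theta$ be a graph, not necessarily finite or connected, whose edges are oriented
and labeled by letters from a finite set $S$. Every path is then labeled by a word in
$S^{\pm1}$. A path is {\em reduced} if it does not backtrack. A {\em piece} is a reduced
path whose label is also the label of a different path in $\Theta$. We say that $\Theta$
satisfies $C'(1/6)$ if the labels of reduced paths are reduced words, and every piece
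contained in a simple cycle $\gamma$ has length less than $|\gamma|/6$. Put
$$G(\Theta)=\langle S\mid \hbox{labels of the simple cycles of }\Theta\rangle.$$
The next result goes back to Gromov \cite{G2}. See Ollivier \cite{Oll} and, for infinite
graphs, Gruber \cite{Gr}.

\begin{lm}\label{graphical} If $\Theta$ satisfies $C'(1/6)$, then
\begin{enumerate}
\item every label preserving map from a component of $\Theta$ to the Cayley graph of
$G(\Theta)$ is injective;
\item $G(\Theta)$ is torsion-free;
\item every non-empty reduced word which is equal to $1$ in $G(\Theta)$ contains the label
of more than a half of some simple cycle of $\Theta$.
\end{enumerate}
\end{lm}

\subsection{Embedding Theorems}

\begin{lm}\label{bors} {\rm (Theorem 1.1 in \cite{BORS}.)}
Suppose that a non-deterministic Turing machine solves the word problem of a finitely
generated group $G$ in time at most $T(n)$, where $T^4$ is superadditive. Then $G$ is a
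subgroup of a finitely presented group which has an isoperimetric function equivalent to
$n^2T(n^2)^4$.
\end{lm}

\begin{lm}\label{gordon} {\rm (Gordon; see Lemma 3.6 in \cite{Mi}.)}
Let $w$ be a non-trivial element of a finitely presented group $P$. Then $P$ embeds into
a finitely presented group which is the normal closure of $w$.
\end{lm}

\section{Forbidden Partitions}

We say that two sets of vertices of a graph {\em touch} if they intersect or are joined
by an edge.

\begin{df}\label{rigid}{\rm
Let $a,r$ be positive integers and put $b=2(a+r+2)$. A graph with $n$ vertices is called
{\em $(a,r)$-rigid} if it has the following two properties.
\begin{description}
\item[(R1)] The $r$-neighborhood of every set of at least $0.01n$ vertices contains at
least $0.99n$ vertices.
\item[(R2)] Let $\Delta\ge2$ be an integer with $\Delta^b\le n$. Consider at most
$\Delta^{a+r+1}$ disjoint sets of vertices. Suppose that each of them has at most
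$n/\Delta^a$ elements and touches at most $\Delta$ of these sets. Then their union has
fewer than $0.98n$ elements.
\end{description}}
\end{df}

Property (R1) is a weak form of expansion. Property (R2) does not follow from expansion:
it fails for a $3$-regular graph which covers a much smaller, but still large, graph. We
prove it by a first moment computation of the type that gives the edge-vertex entropy
inequality for random regular graphs \cite{Bo}, \cite{BS}.

\begin{lm}\label{random}
For every $d\ge3$ there are positive integers $a,r$ and a number $\varepsilon\in(0,0.04]$
such that the following holds with probability tending to $1$. Every graph obtained from
a random $d$-regular graph with $n$ vertices by deleting at most $\varepsilon n$ edges is
$(a,r)$-rigid.
\end{lm}

\pf Take $h$ from Lemma \ref{boll} and put
$$\varepsilon=\min(h/200,\ 0.04),\qquad r=\lceil d/\varepsilon\rceil,\qquad a=5(d+r+10).$$
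Let $X$ be the graph that remains after the deletion.

If $0.01n\le|A|\le0.99n$, then at least $0.01hn-\varepsilon n\ge\varepsilon n$ edges of
$X$ leave $A$. So the $1$-neighborhood of $A$ has at least $|A|+\varepsilon n/d$
vertices. Repeating this at most $r$ times, we get (R1).

To prove (R2) we work in the pairing model, with $n\ge7$. Fix $\Delta\ge2$ with
$\Delta^b\le n$, and put $N=\Delta^{a+r+1}$ and $k=\lceil1.2n\rceil$. A {\em pattern}
consists of disjoint, possibly empty, sets of vertices $C_1,\dots,C_N$ of size at most
$n/\Delta^a$, together with a list of $\Delta$ indices for each $i=1,\dots,N$. We say
that an edge {\em obeys} the pattern if, for some $i$ and some $i'$ in the list of $i$, it
joins a vertex of $C_i$ to a vertex of $C_{i'}$.

Suppose that (R2) fails in $X$ for this $\Delta$. The offending sets, with the lists of
the sets which they touch, give a pattern. Every edge of $X$ with both ends in their union
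obeys this pattern. The number of such edges is at least
$$\frac{dn}2-0.02dn-\varepsilon n\ge1.4n\ge k.$$

Now fix a pattern, and let us estimate the probability that $k$ edges of the random
matching obey it. We can choose one half-edge from each of these $k$ edges in at most
$2^{dn}$ ways. For each chosen half-edge the pattern allows at most $dn\Delta^{1-a}$
partners. Since $dn-2k\ge dn/10$ and $10\le\Delta^4$, inequality (\ref{pairs}) bounds the
probability by
$$2^{dn}\,(10\Delta^{1-a})^k\le\Delta^{(d+6-1.2a)n}.$$

It remains to count the patterns. The sets $C_i$ can be chosen in at most
$(N+1)^n\le\Delta^{(a+r+2)n}$ ways. Since $\Delta N\le\sqrt n$, the lists can be chosen in
at most $N^{\Delta N}\le(\sqrt n)^{\sqrt n}\le\Delta^n$ ways. So the probability that some
pattern is obeyed by $k$ edges is at most
$$\Delta^{(d+r+9-0.2a)n}=\Delta^{-n}.$$
The sum of these numbers over all $\Delta\ge2$ tends to $0$. $\Box$

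\section{Estimating the Fibers of Lipschitz Maps}

Throughout this section $X$ is an $(a,r)$-rigid graph with $n$ vertices, and
$b=2(a+r+2)$. For a map $f$ defined on the vertices of $X$, let $\nu(f)$ be the smallest
number of fibers of $f$ whose union contains at least $0.99n$ vertices.

\begin{lm}\label{gap}
Let $\Delta\ge2$ be an integer with $\Delta^b\le n$. Suppose that every fiber of $f$
touches at most $\Delta$ fibers. If $\nu(f)\le\Delta^{a+r+1}$, then
$\nu(f)\le\Delta^{a+r}$.
\end{lm}

\pf Take $\nu(f)$ fibers which cover at least $0.99n$ vertices. Call a fiber {\em small}
if it has at most $n/\Delta^a$ elements, and {\em large} otherwise. By (R2), the small
fibers among the chosen ones cover fewer than $0.98n$ vertices. Hence the union $A$ of
the large fibers has at least $0.01n$ vertices.

There are at most $\Delta^a$ large fibers. By induction on $i$, the $i$-neighborhood of
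$A$ is contained in a union of at most $\Delta^{a+i}$ fibers. For $i=r$ this neighborhood
has at least $0.99n$ vertices by (R1). $\Box$

\begin{prop}\label{fibers}
Let $(\sigma_t)$ be a $K$-combing of a discrete space $Z$, and let $f\colon X\to Z$ be
$L$-Lipschitz. Let $\Delta\ge2$ be an integer such that, for all $t$ and all vertices $v$,
the ball of radius $KL+K$ about $\sigma_tf(v)$ has at most $\Delta$ points. Then
$\nu(f)\le\Delta^b$.
\end{prop}

\pf We may assume that $\Delta^b\le n$, since always $\nu(f)\le n$. Put $f_t=\sigma_tf$.
The map $f_0$ is constant, and $f_t=f$ for large $t$ because $X$ is finite.

Each $f_t$ is $(KL+K)$-Lipschitz. So each fiber of $f_t$ touches at most $\Delta$ fibers
of $f_t$. Further, if $f_t(v)=z$ then $f_{t+1}(v)$ lies in the ball of radius $K$ about
$z$. So each fiber of $f_t$ is covered by at most $\Delta$ fibers of $f_{t+1}$, whence
$$\nu(f_{t+1})\le\Delta\,\nu(f_t).$$

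We claim that $\nu(f_t)\le\Delta^{a+r}$ for all $t$. This is clear for $t=0$. If it is
true for $t$, then $\nu(f_{t+1})\le\Delta^{a+r+1}$, and Lemma \ref{gap} shows that it is
true for $t+1$. $\Box$

\medskip

Theorem \ref{th2} follows from Lemma \ref{random}, with no edges deleted, and
Proposition \ref{fibers}.

\section{A Group Containing Rigid Graphs}\label{group}

From now on $d=3$, and $a,r,\varepsilon$ are given by Lemma \ref{random}. Put $D=6^7$ and
$n_j=D^j$.

\subsection{The Graphs}

\begin{lm}\label{graphs}
There are integers $C$ and $j_0\ge2$ such that for every $j\ge j_0$ there is an
$(a,r)$-rigid graph $X_j$ with $n_j$ vertices and with the following properties.
\begin{enumerate}
\item All degrees are at most $3$, and there are at least $1.4n_j$ edges.
\item There are no cycles of length at most $6j$.
\item Every component has diameter at most $Cj$.
\item Some component has at least $0.99n_j$ vertices.
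\end{enumerate}
\end{lm}

\pf Let $n=n_j$. In the pairing model, a cycle of length $i\le n$ is determined by a
sequence of $i$ vertices and an ordered pair of half-edges at each of them. By
(\ref{pairs}) the expected number of such cycles is at most $(6n)^in^{-i}=6^i$. So the
expected number of cycles of length at most $6j$ is at most $2\cdot6^{6j}=o(n)$. Thus for
large $j$ there is a $3$-regular graph which satisfies the conclusion of Lemma
\ref{random} and has at most $\varepsilon n/2$ such cycles. Delete one edge from each of
them.

Next put $\eta=\varepsilon/3$. Choose a non-isolated vertex, and let $e(\rho)$ be the
number of edges with both ends in the ball of radius $\rho$ about it. Take the least
$\rho\ge1$ with $e(\rho+1)\le(1+\eta)e(\rho)$. Then $(1+\eta)^{\rho-1}\le e(\rho)\le3n/2$,
so $\rho=O(j)$. Delete the edges which leave this ball; there are at most $\eta e(\rho)$
of them. The ball becomes a component. Set it aside and repeat the procedure with the
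rest of the graph. Altogether this deletes at most $3\eta n/2=\varepsilon n/2$ edges.

We have deleted at most $\varepsilon n$ edges, so the resulting graph is rigid and has
properties 1--3. By (R1), a union of components with at least $0.01n$ vertices has at
least $0.99n$ vertices. If all components had fewer than $0.01n$ vertices, some union of
them would have between $0.01n$ and $0.02n$ vertices. So one component has at least
$0.01n$ vertices, and property 4 follows. $\Box$

\subsection{The Labels}

Each label will have two coordinates. The first one, the {\em color}, provides small
cancellation. The next lemma is a case of Osajda's theorem \cite{Os}, and we follow his
method. We give the proof because we need the colorings to be constructed one after
another.

\begin{lm}\label{colors}
Let $s=(192D)^4$. For any colorings of the edges of the graphs $X_i$, $j_0\le i<j$, with
$s$ colors, there is a coloring of the edges of $X_j$ with these colors such that
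\begin{description}
\item[(a)] adjacent edges have different colors;
\item[(b)] for $j_0\le i<j$, no reduced path of length $i$ in $X_j$ has the same sequence
of colors as a reduced path in $X_i$;
\item[(c)] different directed reduced paths of length $j$ in $X_j$ have different
sequences of colors.
\end{description}
\end{lm}

\pf Color the edges of $X_j$ independently and uniformly. Reduced paths of length
$i\le j$ in $X_j$ are simple. At most $i2^i\le4^i$ of them pass through a given edge $e$.
The graph $X_i$ has at most $(3D)^i$ reduced paths of length $i$. We estimate the weights,
in the sense of Lemma \ref{lll}, of the bad events involving $e$.

The violations of (a) have total weight at most $16/s$. For a fixed $i$, the violations of
(b) have total weight at most $4^i\,2^i\,(3D)^is^{-i}\le4^{-i}$.

If (a) holds, then a path is determined by its sequence of colors and by its vertex at any
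one moment. So for (c) it is enough to consider pairs of paths $e_1\dots e_j$ and
$e_1'\dots e_j'$ which are never at the same vertex at the same moment. If $e_t=e'_t$ as
unoriented edges, then the two paths cross this edge in opposite directions. Their union
is then a tree, and after that moment they stay on different sides of this edge. Hence
$e_t\ne e'_t$ for at least $j-1$ values of $t$.

Join $e_t$ to $e'_t$ for each of these $t$. We get a multigraph, whose vertices are edges
of $X_j$, without loops and with degrees at most $2$. A component of it with $c\ge1$ edges
has at least $\max(c,2)$ vertices, so all its vertices get the same color with
probability at most $s^{-c/2}$. Thus the two sequences of colors coincide with
probability at most $s^{-(j-1)/2}\le s^{-j/4}$. The total weight of these events is at most
$$4^j\,(3D)^j\,2^{2j}\,s^{-j/4}=4^{-j}.$$

Since $16/s+\sum_{i\ge2}4^{-i}<1/2$, Lemma \ref{lll} applies. $\Box$

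\medskip

Color the graphs $X_j$ successively by Lemma \ref{colors}, and orient every edge. The
second coordinate of a label is a {\em bit} $\theta\in\{0,1\}$. It will be used only in
Section \ref{actions}.

Let $q=q_j$ be the largest integer with $(4s)^q\le6^j$. Then $q_j\le j$ and
$q_j\to\infty$. We take $j_0$ so large that $q_j\ge1$. Choose a maximal family of
vertex-disjoint simple directed paths of length $q$ in $X_j$, and let $p$ be the number of
vertices on these paths. The remaining vertices span a forest, because every cycle
contains a simple path of length $q$. Therefore $1.4n_j\le(n_j-p)+3p$, that is,
$p\ge0.2n_j$.

The {\em type} of a path is its sequence of colors together with the record of which
edges it crosses in the positive direction. There are at most $(2s)^q$ types. Divide the
chosen paths of each type into {\em packets} of $2^q$ paths, discarding fewer than $2^q$
paths of each type. The discarded paths contain at most $(j+1)6^j\le0.1n_j$ vertices.
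We call the remaining paths {\em marked}. They cover at least $0.1n_j$ vertices.

Assign bits to the edges of the marked paths so that every sequence from $\{0,1\}^q$
occurs exactly once in each packet. All other edges get the bit $0$. Finally, label an
edge of color $\alpha$ and bit $\theta$ by a letter $x_{\alpha,\theta}$.

Whenever a choice was made in this section, we take the lexicographically first one. Let
$\Theta$ be the disjoint union of the labeled graphs $X_j$, $j\ge j_0$, and put
$G=G(\Theta)$.

\begin{lm}\label{G}
The graph $\Theta$ satisfies $C'(1/6)$. The word problem of $G$ is solvable in time
$2^{2^{O(\ell)}}$, where $\ell$ is the length of the word. Each element
$g_\alpha=x_{\alpha,0}\iv x_{\alpha,1}$ has infinite order.
\end{lm}

\pf By (a), the labels of reduced paths are reduced words. Suppose that a reduced path of
length $j$ in $X_j$ has the same label as a different path in some $X_i$. The second path
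is also reduced. The case $i=j$ contradicts (c). The case $i>j$ contradicts (b) for $X_i$.
The case $i<j$ contradicts (b) for $X_j$, applied to the initial subpaths of length $i$.
So pieces in $X_j$ have length less than $j$, while cycles have length more than $6j$.

All the conditions imposed on $X_j$ and on its labels are finite. So the labeled graph
$X_j$ can be found by exhaustive search in time exponential in a polynomial of $n_j$, that
is, in time $2^{2^{O(j)}}$. By part 3 of Lemma \ref{graphical}, Dehn's algorithm solves the
word problem in $G$. On a word of length $\ell$ it needs only the cycles of length less
than $2\ell$, and these lie in the graphs $X_j$ with $j<\ell/3$. This gives the time bound.

Part 3 of Lemma \ref{graphical} also shows that $g_\alpha\ne1$. By part 2, $g_\alpha$ has
infinite order. $\Box$

\medskip

Fix a vertex in every component of $X_j$. Let $\iota_j\colon X_j\to G$ be the label
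preserving map which takes these vertices to $1$. It is $1$-Lipschitz, it is injective on
each component, and its image lies in the ball of radius $Cj$ about $1$.

\section{Higman Embedding}

In this section we prove Theorem \ref{th1}. By Lemma \ref{G} we can apply Lemma \ref{bors}
with $T(\ell)=2^{2^{c\ell}}$ for a suitable $c$. We obtain a finitely presented group $H$
which contains $G$ and has a recursive isoperimetric function. Therefore the word problem
in $H$ is solvable.

Suppose that $H$ embeds coarsely into a combable space of subexponential geometry. The
inclusion of a finitely generated subgroup is a coarse embedding, so the same is true for
$G$. Lemma \ref{discrete} gives a discrete space $Z$ with a $K$-combing $(\sigma_t)$ and
an $L$-Lipschitz map $\phi\colon G\to Z$ all of whose fibers have at most $m$ elements.

Consider the $L$-Lipschitz map $f=\phi\iota_j\colon X_j\to Z$. Its image lies within
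distance $O(j)$ of $o$. The sequence $\sigma_t(o)$ takes only finitely many values, and
$$\dist(\sigma_tf(v),\sigma_t(o))\le K\,\dist(f(v),o)+K.$$
Hence all points $\sigma_tf(v)$ lie within distance $C'j$ of $o$, where $C'$ does not
depend on $j$. So we can apply Proposition \ref{fibers} with
$$\Delta_j=\max(2,\ V(KL+K,\,C'j))=e^{o(j)}.$$
It shows that at most $\Delta_j^b$ fibers of $f$ cover $0.99n_j$ vertices. At least
$0.98n_j$ of these vertices are in the largest component of $X_j$. Each fiber of $f$ has
at most $m$ vertices in this component. Thus
$$0.98\,D^j\le m\Delta_j^b=e^{o(j)},$$
which is impossible for large $j$. Theorem \ref{th1} is proved.

\medskip

{\bf Remark 1.} We used only that $\phi$ is Lipschitz and has fibers of bounded
cardinality. So $H$ has no map with these two properties into a discrete combable space in
which $\log V(R,\rho)=o(\rho)$. In particular, no Cayley graph of $H$ is a subgraph of a
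combable graph of bounded degree.

\section{Actions on Combable Graphs}\label{actions}

The orbit map of an action need not be a coarse embedding, so Theorem \ref{th3} needs one
more argument. As in Gromov's work \cite{G2}, we use the labels of paths in $X_j$ to
simulate a random walk on the group. Below $\|\cdot\|$ is the $\ell^2$-norm.

\begin{lm}\label{spread}
For every $\eta>0$ there is $\delta>0$ with the following property. Let $g$ be a
permutation of a set which has no finite orbits, and let $\xi$ be a probability vector on
this set with $\|\xi\|\ge\eta$. Then $\|\xi-g\xi\|\ge\delta$.
\end{lm}

\pf Let $M=\lceil4/\eta^2\rceil$ and $\zeta=\frac1M\sum_{i=0}^{M-1}g^i\xi$. Since all orbits
are infinite, the coordinates of the probability vector $\zeta$ are at most $1/M$. So
$\|\zeta\|\le M^{-1/2}\le\eta/2$. Therefore
$\eta/2\le\|\xi-\zeta\|\le M\|\xi-g\xi\|$, and we can take $\delta=\eta/(2M)$. $\Box$

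\begin{lm}\label{elliptic}
Let $G$ act by automorphisms on a connected combable graph $Y$ of bounded degree. Then,
for some color $\alpha$, all orbits of $g_\alpha$ are finite.
\end{lm}

\pf An automorphism of $Y$ with one finite orbit has only finite orbits, because $Y$ is
connected and locally finite. So suppose, by contradiction, that no $g_\alpha$ has a
finite orbit.

The maps $f_j(v)=\iota_j(v)o$ are $L$-Lipschitz, where
$L=\max\dist(o,x_{\alpha,\theta}o)$. By Proposition \ref{fibers}, $\nu(f_j)\le N$ for some
$N$ which does not depend on $j$. The marked paths cover at least $0.1n_j$ vertices, and
at most $0.01n_j$ vertices lie outside $N$ suitable fibers. Hence some fiber $F$ of $f_j$
contains a proportion at least $c=0.9/N$ of the vertices of the marked paths.

Put $\eta=c^2/2$ and take $\delta$ from Lemma \ref{spread}. Fix an integer
$m_0>4/\delta^2$, and then fix $j$ so large that $2m_0/(q_j+1)\le c^2/2$.

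Choose a marked path $(v_0,\dots,v_q)$ and two indices $i,i'\in\{0,\dots,q\}$
independently and uniformly. By the Cauchy--Schwarz inequality, both $v_i$ and $v_{i'}$
belong to $F$ with probability at least $c^2$. The probability that $|i-i'|<m_0$ is at
most $c^2/2$. Therefore there are a packet and indices $i,i'$ with $m=i'-i\ge m_0$ such
that $v_i,v_{i'}\in F$ for a proportion at least $\eta$ of the paths in this packet.

Let $w$ be the label of the subpath from $v_i$ to $v_{i'}$. Then
$\iota_j(v_{i'})=\iota_j(v_i)w$. So if both vertices are in $F$, then $wo=o$. When the path
runs over our packet, $w$ runs uniformly over the $2^m$ words
$$y_{1,\theta_1}y_{2,\theta_2}\cdots y_{m,\theta_m},\qquad\theta_1,\dots,\theta_m\in\{0,1\}.$$
Here $y_{u,\theta}=x_{\alpha_u,\theta}^{\pm1}$, and the color $\alpha_u$ and the sign do
not depend on the bits.

Consider the operators $P_u=(y_{u,0}+y_{u,1})/2$ on $\ell^2(Y)$. Let $\xi_{m+1}$ be the
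indicator function of $o$, and put $\xi_u=P_u\xi_{u+1}$ for $u=m,\dots,1$. These are
probability vectors, and we have shown that $\xi_1(o)\ge\eta$. The operators $P_u$ have
norm at most $1$, so $\|\xi_u\|\ge\eta$ for all $u$.

The element $y_{u,0}\iv y_{u,1}$ is conjugate to $g_{\alpha_u}^{\pm1}$, so it has no finite
orbits. By the parallelogram law and Lemma \ref{spread},
$$\|\xi_u\|^2=\|\xi_{u+1}\|^2-\frac14\|\xi_{u+1}-y_{u,0}\iv y_{u,1}\xi_{u+1}\|^2
\le\|\xi_{u+1}\|^2-\frac{\delta^2}4.$$
Thus $\|\xi_1\|^2\le1-m\delta^2/4<0$, a contradiction. $\Box$

\medskip

Recall that in Higman's group
$$J=\langle h_i,\ i\in{\bf Z}/4{\bf Z}\mid h_{i+1}\iv h_ih_{i+1}=h_i^2\rangle$$
all four generators have infinite order \cite{Hi}. The proof of the next lemma is Higman's
proof that $J$ has no non-trivial finite quotients.

\begin{lm}\label{higman}
If $J$ acts on a set so that all orbits of each $h_i$ are finite, then the action is
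trivial.
\end{lm}

\pf Suppose not. Let $p$ be the smallest prime which divides the length of an orbit of one
of the generators, say the length of the $h_i$-orbit of a point $y$. Let $m$ be the least
common multiple of the lengths of the $h_{i+1}$-orbits of $y$ and $h_iy$. Then
$$h_i^{2^m}y=h_{i+1}^{-m}h_ih_{i+1}^my=h_iy,$$
so $p$ divides $2^m-1$. The order of $2$ modulo $p$ is greater than $1$ and divides both
$m$ and $p-1$. Hence a prime smaller than $p$ divides the length of an orbit of $h_{i+1}$,
contrary to the choice of $p$. $\Box$

\medskip

\noindent{\em Proof of Theorem \ref{th3}.} By Lemma \ref{G} the elements $g_\alpha\in H$
have infinite order. So we can form the multiple HNN extension $P$ of $H*J$ with stable
letters $z_{\alpha,i}$ and relations
$$z_{\alpha,i}\iv g_\alpha z_{\alpha,i}=h_i$$
for all colors $\alpha$ and all $i$. The group $P$ is finitely presented. By Lemma
\ref{gordon} it embeds into a finitely presented group $Q$ which is the normal closure of
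$h_1$. Clearly $Q$ is infinite.

Let $Q$ act on a connected combable graph of bounded degree. By Lemma \ref{elliptic},
applied to the subgroup $G$, some $g_\alpha$ has only finite orbits. All four elements
$h_i$ are conjugate to $g_\alpha$, so they too have only finite orbits. By Lemma
\ref{higman}, $h_1$ acts trivially. Therefore $Q$ acts trivially. $\Box$

\end{document}
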